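\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\ce}{\mathsf{c}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Gen}{\mathcal{G}}
\newcommand{\GUE}{\mathrm{GUE}}
\newtheorem{tthm}{Theorem}
\newtheorem{prop}{Proposition}[section]

\begin{document}
\title{Limit profiles of ASEP for all initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a vanishing error, the total variation distance to equilibrium of the asymmetric simple exclusion process (ASEP) on a segment, for an arbitrary sequence of initial configurations. One minus the distance is the product of a last passage probability for the Young diagram of the configuration and two probabilities for colliding Brownian motions. This removes the KPZ-type hypothesis from a theorem of Henriquez Bernal and Nejjar. As applications, we characterize the initial data whose profile does not depend on the asymmetry, and we obtain Gumbel and discontinuous profiles. If the mixing time is of order $T$, the cutoff window lies between $(T/\log T)^{1/3}$ and $T^{1/2}$, and both orders occur.
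\end{abstract}

\section{Introduction}
We consider ASEP with $k$ particles on $[1;N]=\{1,\dots,N\}$. A particle jumps one step to the right at rate $p$ and one step to the left at rate $q=1-p$, provided the target site is empty and lies in the segment. We fix $p\in(1/2,1)$ and put $\gamma=p-q$, $Q=q/p$. Let $\pi$ be the stationary measure and $P^\xi_t$ the law at time $t$ of the process started from $\xi$. Our object of study is
\[
d_\xi(t)=\|P_t^\xi-\pi\|_{\mathrm{TV}} .
\]
For $k/N\to\alpha\in(0,1)$, Bufetov and Nejjar \cite{BN} showed that $\max_\xi d_\xi$ has an $N^{1/3}$ window and a Tracy--Widom $\GUE$ profile. For a given sequence $\xi^N$, Henriquez Bernal and Nejjar proved the following.

\begin{tthm}[Theorem 5 of \cite{HN}]\label{old}
Extend $\xi^N$ to $\Z$. Label the particles $X_j$ from right to left and the holes $H_j$ from left to right, so that $X_k$ is the leftmost particle and $H_{N-k}$ the rightmost hole of $\xi^N$. Let $t=(DN+cN^{1/3})/\gamma$ with $D>0$, and let $\delta,\kappa\in(0,1/3)$. Suppose that for $j\in\{0,\pm N^\delta\}$ both
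\[
\Pb(X_{k+j}(t)\le N-k-N^\kappa)\quad\text{and}\quad \Pb(H_{N-k+j}(t)\ge N-k+N^\kappa)
\]
converge to $1-F(c)$, where $F$ is a continuous distribution function. Then $d_{\xi^N}(t)\to1-F(c)$.
\end{tthm}

In \cite{HN} the hypothesis is verified for flat, half-flat and step initial data. It can fail, since other windows occur. Here we find the profile without any such hypothesis and for any number of particles.

Let $\lambda_i$ be the number of holes to the right of the $i$th particle from the left, with $\lambda_i=0$ for $i>k$. This defines a Young diagram $\lambda=\{(i,j)\in\N^2:j\le\lambda_i\}$, whose transpose we call $\lambda'$. Put independent $\mathrm{Exp}(1)$ weights on the cells of $\N^2$. Let $G(i,j)$ be the largest weight of a path from $(1,1)$ to $(i,j)$ with steps $(1,0)$ and $(0,1)$. For finite $\Lambda\subset\N^2$ set
\[
G(\Lambda)=\max_{(i,j)\in\Lambda}G(i,j),\qquad T(\Lambda)=\max_{(i,j)\in\Lambda}(\sqrt i+\sqrt j)^2,\qquad \max\emptyset=0,
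\]
and let $\lambda^{>m}=\{(i,j)\in\lambda:i,j>m\}$. From now on $\lambda$ is the diagram of $\xi^N$ and $T=T(\lambda)$. The condition $T\to\infty$ only says that $\xi^N$ needs a diverging number of jumps to reach the most likely configuration. We begin with three applications of our main theorem.

\begin{tthm}\label{thmLPP}
Let $T\to\infty$. Then
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\big|d_{\xi^N}(t)-\Pb(G(\lambda)>\gamma t)\big|=0
\]
holds if and only if
\begin{equation}\label{cond}
\big(T-\max(\lambda_1,\lambda_1')\big)/\sqrt T\to\infty .
\end{equation}
\end{tthm}

Under \eqref{cond}, every limit theorem for $G(\lambda)$ is thus a limit profile, on whatever scale it holds, and $p$ only affects the speed of time.

If \eqref{cond} fails, a few outlying particles or holes matter. For $x_1\le\dots\le x_m$ consider the Brownian motions with asymmetric collisions of \cite{KPS},
\begin{equation}\label{sde}
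X_i(\tau)=x_i+\beta_i(\tau)-pL_i(\tau)+qL_{i-1}(\tau),\qquad X_1\le\dots\le X_m .
\end{equation}
The $\beta_i$ are independent standard Brownian motions and $L_0=L_m=0$. The other $L_i$ are continuous and nondecreasing, start at $0$, and grow only when $X_i=X_{i+1}$. Put
\[
\B(x_1,\dots,x_m)=\Pb(X_1(1)>0).
\]
Entries $+\infty$ are omitted, the empty tuple has value $1$, and $\B=0$ if $x_1=-\infty$. For an infinite sequence $x$, let $\B(x)$ be the decreasing limit of $\B(x_1,\dots,x_m)$.

\begin{tthm}\label{thmBM}
Let $T\to\infty$. Pass to a subsequence along which, for all $i$ and $m$,
\[
\frac{T-\lambda_i}{\sqrt T}\to a_i,\qquad\frac{T-\lambda'_i}{\sqrt T}\to a_i',\qquad\frac{T-T(\lambda^{>m})}{\sqrt T}\to b_m\qquad\text{in }[0,\infty],
\]
and let $b=\lim_m b_m$. Then for $c\ne-b$,
\[
\lim_{N\to\infty} d_{\xi^N}\Big(\frac{T+c\sqrt T}{\gamma}\Big)=1-\B\big((\sqrt\gamma(c+a_i))_{i\ge1}\big)\,\B\big((\sqrt\gamma(c+a'_i))_{i\ge1}\big)\,\mathbf 1_{\{c>-b\}} .
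\]
\end{tthm}

One far outlying hole gives a Gaussian profile, a situation described but not treated in \cite{HN}. A square with one suitably long row gives a profile with a jump.

Next, let $t_\xi(\varepsilon)=\inf\{t:d_\xi(t)\le\varepsilon\}$. There is always cutoff, and we find the extreme sizes of the window.

\begin{tthm}\label{thmW}
For $\varepsilon\in(0,1/2)$ there is $C=C(\varepsilon,p)$ such that, for all $N,k,\xi$ with $T\ge C$, we have $|t_\xi(\varepsilon)-T/\gamma|\le C\sqrt T$ and
\[
C^{-1}(T/\log T)^{1/3}\le t_\xi(\varepsilon)-t_\xi(1-\varepsilon)\le C\,T^{1/2}.
\]
Both orders are attained with $k=\lfloor N/2\rfloor$ and $T$ of order $N$. There are also such initial data with a window $o(N^{1/3})$ and the Gumbel profile $1-\exp(-e^{-c})$.
\end{tthm}

\subsection{Main abstract Theorem}
Theorems \ref{thmLPP}--\ref{thmW} are derived in Section \ref{secapp} from the next result. The limits appearing in it exist along a subsequence of any given sequence, so they impose no restriction.

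\begin{tthm}\label{main}
Let $\xi^N$ be arbitrary initial configurations and let $t_N\to\infty$. Suppose that for all $i$ and $m$,
\[
\frac{\gamma t_N-\lambda_i}{\sqrt{t_N}}\to x_i,\qquad\frac{\gamma t_N-\lambda'_i}{\sqrt{t_N}}\to x'_i,\qquad\Pb\big(G(\lambda^{>m})\le\gamma t_N\big)\to F_m,
\]
with $x_i,x_i'\in[-\infty,\infty]$. Let $F$ be the increasing limit of the $F_m$. Then
\[
\lim_{N\to\infty}d_{\xi^N}(t_N)=1-\B(x)\,\B(x')\,F .
\]
\end{tthm}
\begin{proof}
Let $m\to\infty$ in Theorem \ref{lower} of Section \ref{seclower} and Theorem \ref{upper} of Section \ref{secupper}.
\end{proof}

Whenever Theorem \ref{old} applies, the whole transition takes time $o(\sqrt T)$, so \eqref{cond} holds by Theorem \ref{thmBM}. The function $F$ of Theorem \ref{old} is then the limit law of $(G(\lambda)-DN)/N^{1/3}$. In general the law of $G(\lambda)$ is an explicit Fredholm determinant (Proposition \ref{backward}). We do not classify all its limits on windows $o(\sqrt T)$, and we do not let $p$ vary with $N$.

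\subsection{Related Literature}
The order of the mixing time was found in \cite{BBHM}, where the hitting time method of Section \ref{secupper} originates. Cutoff was proved in \cite{LL}, also for initial data with a macroscopic profile. Besides \cite{BN,HN}, limit profiles are known for the biased card shuffling \cite{Z} and for ASEP with one open boundary \cite{HS}.

On $\Z$, ASEP converges to the KPZ fixed point \cite{QS,ACH}, and \cite{QS} proceeds by comparison with the totally asymmetric process (TASEP). These results concern one window of width $t^{2/3}$ at a fixed density. A general diagram may involve a diverging number of windows, at densities tending to $0$ or $1$ at any speed. We therefore prove a uniform comparison, Theorem \ref{compare}. It cannot include the first few particles, whose laws depend on $p$ \cite{TW}. This is the origin of the factors $\B$.

For the comparison we build a Fredholm determinant that nearly solves the backward equation of ASEP, with an error of one sign. That determinants solve this equation exactly for TASEP was verified in \cite{NQR}. Our construction uses the Hall--Littlewood Gibbs weight of \cite{CD}, the telescoping mechanism of the matrix ansatz \cite{DEHP}, and the discrete Laguerre ensemble of \cite{BO}. Other borrowed ideas are credited where they appear.

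\section{Preliminaries}
Constants $C$ depend only on $p$. Bounds involving a parameter $m$ are claimed for large $m$. Sets $\Lambda\subset\N^2$ are finite, and cells which leave $\N^2$ under a translation are discarded. The \emph{depth} of a cell $\ce=(i,j)$ is $|\ce|=\min(i,j)$. The depth of a set is the least depth of its cells. A set has at most two maximal cells of each depth.

\subsection{Couplings and second class particles}
We identify a configuration with its set of particles $Y=\{y_1<y_2<\cdots\}$ and put
\[
n_Y(x)=|Y\cap(-\infty,x]|,\qquad\lambda(Y)=\{(i,j)\in\N^2:n_Y(i-j)\ge i\}.
\]
We shift the segment to $[k-N+1;k]$, so that this agrees with the earlier definition and $y_i=i-\lambda_i$. ASEP removes each removable cell at rate $p$ and adds each addable cell of the $k\times(N-k)$ box at rate $q$. Hence $\pi(\lambda)\propto Q^{\#\lambda}$, and
\begin{equation}\label{stat}
\pi\big(\lambda\not\subset[1;m]^2\big)\le CQ^m .
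\end{equation}
Dropping the box gives the \emph{free chain}. It is an ASEP on $\Z$, and its stationary probability of $\emptyset$ is $\pi_0=\prod_{n\ge1}(1-Q^n)$. Attaching clocks to cells couples these chains so that inclusion is preserved and a chain in a box stays inside the free one.

Let $\omega_t$ be ASEP on $\Z$ with $p$ and $q$ exchanged, started from $\Z_{>0}$, and let $\mu_t=\lambda(\omega_t)$. The law of the growing diagram $\mu_t$ is invariant under transposition.

Part (a) below adapts an inequality of Andjel \cite{An} for symmetric exclusion. Part (b) is in the spirit of \cite{BBHM,HN}.

\begin{prop}\label{split}
Consider ASEP with finitely many particles, on a segment or on $\Z$, with semigroup $P_t$. Give second class to the set $A$ of the $K$ leftmost particles, and first class to the rest $B$.

(a) If $f,g\ge0$ are bounded and do not decrease when a particle moves right, then $\E f(A_t)g(B_t)\le P_tf(A)\,P_tg(B)$.

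(b) With probability at least $1-CQ^M$, the set $A_t$ contains the $K-M$ leftmost particles and is contained in the $K+M$ leftmost particles.
\end{prop}
\begin{proof}
(a) We show that $P_{t-\tau}f(A_\tau)\,P_{t-\tau}g(B_\tau)$ is a supermartingale. The generator differs from that of two independent ASEPs only where particles of different classes are adjacent. Their exchange has rate $\rho\in\{p,q\}$. It changes the factor of the left particle from $a$ to $a'\ge a$ and the other factor from $b$ to $b'\le b$. Now
\[
\rho(a'b'-ab)\le\rho(a'-a)b+\rho a(b'-b)\le p(a'-a)b+qa(b'-b),
\]
and the right side is the corresponding term for independent ASEPs.

(b) Condition on the trajectory of $A_t\cup B_t$. The classes, read from left to right, form an ASEP started from the empty diagram, with some edges blocked at prescribed times. This dynamics is monotone and preserves $\pi$. So its law is dominated by $\pi$, and \eqref{stat} applies.
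\end{proof}

\subsection{Duality}
For $r\in\Z_{\ge0}$ and $Y\setminus\omega$ finite, define the \emph{gap} $g(x)=r+n_\omega(x)-n_Y(x)$ and
\begin{equation}\label{W}
W_r(Y,\omega)=\prod_{y\in Y\setminus\omega}\big(1-Q^{g(y-1)}\big).
\end{equation}
Each step of the gap from $n$ to $n-1$ contributes $1-Q^n$. So $W_r\in[0,1]$, and $W_r=0$ if the gap becomes negative. Call $y\in Y$ a \emph{corner} if $y+1\notin Y$. The gap does not increase along consecutive particles, so for finite $Y$
\begin{equation}\label{Wlow}
1-W_r(Y,\omega)\le C\sum_{y\text{ corner}}Q^{g(y)} .
\end{equation}
The following is a form of the self-duality of ASEP, cf.\ \cite{Sch}.

\begin{prop}\label{dual}
Let $Y_t$ be an ASEP and $\omega_t$ an ASEP with $p,q$ exchanged, on the same segment and with any initial states. Then $\E W_r(Y_t,\omega_0)=\E W_r(Y_0,\omega_t)$. The same holds on $\Z$ if $\omega_0=\Z_{>0}$ and $Y_0$ is finite or a state of the free chain.
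\end{prop}
\begin{proof}
We compare the two generators on a pair of adjacent sites, with gap $g$ just before the pair. If $Y$ or $\omega$ is constant on the pair, no exchange alters $W_r$. Otherwise the pair contributes $1-Q^g$ for $(Y,\omega)=(10,01)$, it contributes $1-Q^{g+1}$ for $(01,10)$, and $1$ for $(10,10)$ and $(01,01)$. In these three cases both generators give $pQ^g$, $qQ^{g+1}$ and $-pQ^{g+1}=-qQ^g$ respectively. For $\Z$, let the segment grow.
\end{proof}

For finite $Y$ let $U_t(Y)$ be the probability that ASEP on $\Z$ started from $Y$ lies in $\Z_{>0}$ at time $t$. Since $W_0(Y,\Z_{>0})=\mathbf 1_{\{Y\subset\Z_{>0}\}}$,
\begin{equation}\label{Uup}
U_t(Y)=\E W_0(Y,\omega_t)\le\Pb(\lambda(Y)\subset\mu_t).
\end{equation}
The upper bound also holds for ASEP on a segment, because the dual diagram then stays inside $\mu_t$.

Let $\ell(n)$ be the least integer with $\max(Q,1/2)^{\ell(n)}\le n^{-20}$, and put
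\[
\Lambda^\pm=\{\ce\pm\ell(|\ce|)(1,1):\ce\in\Lambda\}.
\]
Let $Y_\Lambda$ be the configuration with fewest particles whose diagram is the smallest one containing $\Lambda$. Its corners are the points $i-j$ with $(i,j)$ maximal in $\Lambda$. If $\Lambda$ has depth at least $m$, then \eqref{Wlow} and \eqref{Uup} give
\begin{equation}\label{Ulow}
\Pb(\Lambda\subset\mu_t)\le U_t(Y_{\Lambda^-})+C/m .
\end{equation}

\subsection{Finitely many particles}
We need a version of the invariance principle of \cite{KPS}.

\begin{prop}\label{BM}
Fix $m$. If $t\to\infty$ and $(y_i+\gamma t)/\sqrt t\to x_i\in[-\infty,\infty]$ for $i\le m$, then $U_t(\{y_1,\dots,y_m\})\to\B(x_1,\dots,x_m)$. For ASEP on arbitrary segments, the upper limit of the corresponding probability is at most $\B(x_1,\dots,x_m)$.
\end{prop}
\begin{proof}
Let $L_i(\tau)$ be the time up to $\tau$ spent with $y_{i+1}=y_i+1$. The processes $y_i(\tau)-i-\gamma\tau$ satisfy \eqref{sde}, with $\beta_i$ replaced by orthogonal martingales $M_i$ of bracket $\tau-pL_i-qL_{i-1}$. The differences $y_{i+1}-y_i-1$ solve a Skorokhod problem of Harrison--Reiman type. So $L$ is a Lipschitz function of the initial data and of $M$ in the uniform norm \cite{HR,DI}. Comparing with $M=0$ gives $L_i(t)=O(\sqrt t)$ in probability. Hence $M(t\,\cdot)/\sqrt t$ converges to a standard Brownian motion, uniformly in the initial data.

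In \eqref{sde} the average of the $\beta_i$ is independent of their differences, so $X_1(1)$ has density at most $\sqrt m$. Also each $X_i$ stays within a constant times $\max|\beta|$ of $x_i$, so distant groups do not meet. The first claim follows.

On a segment, remove the right boundary and shift the particles to the right by $2\lceil t^{1/4}\rceil$. Both changes increase the probability. With probability tending to $1$, the leftmost particle never moves $t^{1/4}$ to the left before time $t$ \cite[Proposition 3.1]{Ne}, so the left boundary is not reached.
\end{proof}
Adding a particle decreases $U_t$, so $\B(x_1,\dots,x_m)$ is indeed nonincreasing in $m$.

\subsection{Last passage percolation}
The variable $G(i,j)$ has the law of the largest eigenvalue of an $i\times j$ complex Wishart matrix \cite{Jo}. As $|\ce|\to\infty$, the law of $(ij)^{1/6}T(\ce)^{-2/3}(G(\ce)-T(\ce))$ converges to $F_\GUE$, whatever the aspect ratio \cite{Jo,EK}. Put $w(\ce)=\max(i,j)^{1/2}|\ce|^{-1/6}$. Then
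\begin{align}
\Pb\big(|G(\ce)-T(\ce)|\ge\theta w(\ce)\big)&\le Ce^{-\theta/C}&&(\theta\ge0),\label{tail}\\
e^{-C\theta^{3/2}}\le\Pb\big(G(\ce)-T(\ce)\ge\theta w(\ce)\big)&\le Ce^{-\theta^{3/2}/C}&&(1\le\theta\le|\ce|^{1/3},\ |\ce|\ge C).\label{tail2}
\end{align}
For $\theta w\le T(\ce)$ the upper bounds follow from \cite[Theorem 2]{LR}. They extend to larger $\theta$ because $\Pb(G>a+b)\le\Pb(G>a)\Pb(G>b)$ by memorylessness. For the lower bound, cut the diagonal of the rectangle into $\lceil\theta^{3/2}\rceil$ equal blocks. By the $\GUE$ limit, each block independently exceeds its own value of $T+2w$ with probability at least $1/C$.

The next two results are proved in Section \ref{seccomp}.

\begin{prop}\label{stable}
Let $\Lambda$ have depth at least $m$. Obtain $\tilde\Lambda$ by moving each cell $\ce$ by at most $|\ce|^{1/5}$ in each coordinate. Then for all $s$,
\[
|\Pb(G(\Lambda)\le s)-\Pb(G(\tilde\Lambda)\le s)|\le Cm^{-1/20}.
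\]
\end{prop}

\begin{tthm}\label{compare}
For all $t>0$ and all $\Lambda$ of depth at least $m$,
\[
|\Pb(\Lambda\subset\mu_t)-\Pb(G(\Lambda)\le\gamma t)|\le C/\log m .
\]
\end{tthm}

\section{Proof of Theorems \ref{thmLPP}, \ref{thmBM}, \ref{thmW}}\label{secapp}
Cells of $\lambda$ satisfy $w(\ce)\le\sqrt T|\ce|^{-1/6}$. A union bound over maximal cells in \eqref{tail} gives
\begin{equation}\label{union}
\Pb\big(G(\lambda^{>m})>T(\lambda^{>m})+\delta\sqrt T\big)\le C\sum_{n>m}e^{-\delta n^{1/6}/C}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmBM}]
Apply Theorem \ref{main} along further subsequences. We have $x_i=\sqrt\gamma(c+a_i)$ and $x'_i=\sqrt\gamma(c+a'_i)$. If $c>-b$, then \eqref{union} gives $F=1$. If $c+\delta<-b$ with $\delta>0$, then each $\lambda^{>m}$ eventually has a cell with $T(\ce)\ge T+(c+\delta)\sqrt T$. By \eqref{tail}, $F_m\le Ce^{-\delta m^{1/6}/C}$, so $F=0$.
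\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLPP}]
Assume \eqref{cond}. For fixed $m$ we have $(T-T(\lambda\setminus\lambda^{>m}))/\sqrt T\to\infty$. Hence $b=0$, and $\Pb(G(\lambda\setminus\lambda^{>m})>T-\sqrt T)\to0$. If $\gamma t_N\ge T-\sqrt T$, then along subsequences $\B(x)=\B(x')=1$ and $F_m=\lim\Pb(G(\lambda)\le\gamma t_N)$ for every $m$. Theorem \ref{main} gives the claim for these times. At $\gamma t=T-\sqrt T$ both quantities tend to $1$, and monotonicity covers earlier times.

If \eqref{cond} fails, we may assume $a_1<\infty$ along a subsequence. The limit in Theorem \ref{thmBM} is then at least
\[
\Pb\big(\beta_1(1)>\sqrt\gamma(c+a_1)\big)=e^{-\gamma c^2(1+o(1))/2}\qquad(c\to\infty).
\]
For fixed $i$, the variable $(G(i,j)-j)/\sqrt j$ converges to the largest eigenvalue of an $i\times i$ $\GUE$ matrix \cite{Ba}. By Gaussian concentration this eigenvalue exceeds $2\sqrt i+c$ with probability at most $e^{-c^2/2}$. Use this for depths up to $c^{12}$, and \eqref{union} for the others. For large $c$ we get $\limsup_N\Pb(G(\lambda)>T+c\sqrt T)\le3c^{12}e^{-c^2/2}$. This is smaller, since $\gamma<1$.
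\end{proof}

\begin{proof}[Proof of Theorem \ref{thmW}]
\emph{Upper bounds.} By a subsequence argument it suffices to show that each profile in Theorem \ref{thmBM} decreases from $1$ to $0$. Either $b=0$ or one of $a_1,a_1'$ is finite, which settles $c\to-\infty$. As $c\to\infty$, the three factors in Theorem \ref{upper} tend to $1$ for each fixed $m$, by \eqref{union}. This settles the other end.

\emph{Lower bound.} Put $\eta=(\log T/T)^{1/3}$. We claim that for $\Lambda\subset\lambda$, $s\ge T/2$ and $h>0$,
\begin{equation}\label{dens}
\Pb(s<G(\Lambda)\le s+h)\le C\eta h+C/T .
\end{equation}
Given \eqref{dens}, two sequences of times near $T/\gamma$ that differ by $o(1/\eta)$ have the same $x,x',F$. By Theorem \ref{main} they cannot be $t_\xi(\varepsilon)$ and $t_\xi(1-\varepsilon)$.

We may assume that $\Lambda$ is a diagram. The RSK correspondence \cite{Pak,BCGR} is a volume preserving bijection from weights on $\Lambda$ to nonnegative arrays $(\sigma_\ce)_{\ce\in\Lambda}$ that are nondecreasing along rows and columns. It satisfies $\sigma_\ce=G(\ce)$ at maximal cells, and the total weight is linear in $\sigma$. So $\sigma$ has a log-linear density on its cone, and $G(\ce)$ is log-concave by Pr\'ekopa's theorem. In particular its hazard rate is nondecreasing.

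Fix a maximal cell $\ce$. Given $\sigma_\ce=u$, the law of $\sigma-u$ depends on $u$ only through the constraint $\sigma-u\ge-u$. By the FKG inequality it decreases stochastically in $u$. Hence $\Pb(G(\Lambda)=G(\ce)\mid G(\ce)=u)$ is nondecreasing in $u$. It follows that the contribution of $\ce$ to the density of $G(\Lambda)$ at $u$ is at most $\Pb(G(\Lambda)=G(\ce))$ times the hazard rate of $G(\ce)$ at $u$. (This is the argument of \cite{CCK} for Gaussian maxima.) There are at most $T$ maximal cells. So it suffices to find $u_\ce$ such that $\Pb(G(\ce)>u_\ce)\le CT^{-2}$ and the hazard rate is at most $C\eta$ on $(s,u_\ce)$.

If $T(\ce)\le T/4$, take $u_\ce=s$. Otherwise take $u_\ce=T(\ce)+D$, with $D$ as below. By monotonicity, the hazard rate up to $u_\ce$ is at most $-D^{-1}\log\Pb(G(\ce)>T(\ce)+2D)$. If $|\ce|\ge\log^4T$, let $D$ be a large constant times $w(\ce)\log^{2/3}T$, and use \eqref{tail2} and $w(\ce)\ge T^{1/3}/C$. If $|\ce|<\log^4T$, let $D=\sqrt T\log^2T$ and use \eqref{tail}. In this case a single row or column shows $\Pb(G(\ce)>T(\ce)+2D)\ge e^{-C\log^4T}$. This proves \eqref{dens}.

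\emph{Examples.} A single row of length $\lfloor N/2\rfloor$ has window $\sqrt T$. For the short windows we use slow decorrelation, as in \cite{FN}. Let $M=\lfloor N^{0.1}\rfloor$, $J=\lfloor N/(10M)\rfloor$ and $1\le n\le N^{0.01}$. For $1\le a\le n$ choose $\ce_a$ with first coordinate $J+a\lfloor N^{0.8}\rfloor$ and $T(\ce_a)=4J+O(1)$. For integers $\tau\in(M,2M]$ let $G_{a,\tau}$ be the passage time from $\ce_a+(1,1)$ to $\tau\ce_a$. It has the law of $G((\tau-1)\ce_a)$, and
\[
D_{a,\tau}=G(\tau\ce_a)-G(\ce_a)-G_{a,\tau}\ge0 .
\]
The sum $\sum_\tau\E D_{a,\tau}$ telescopes and is at most $CMJ^{1/3}$ by \eqref{tail}. So we can fix $\tau$ with
\[
\sum_a\E\big(D_{a,\tau}+|G(\ce_a)-4J|\big)\le CN^{0.31}.
\]
Let $\lambda$ have the maximal cells $\tau\ce_a$. It fits in the box, $T$ is of order $N$, and \eqref{cond} holds. Moreover $G(\lambda)=4J+\max_aG_{a,\tau}+O(N^{0.31})$ in probability.

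The segments from $\ce_a$ to $\tau\ce_a$ are at mutual distance at least $N^{0.8}/C$. Forcing a path through a cell at distance $N^{0.78}$ from its segment lowers the sum of the two values of $T(\cdot)$ by at least $N^{0.56}/C$, whereas always $w\le\sqrt N$. By \eqref{tail} and a union bound, the maximizing paths stay in disjoint strips with probability $1-o(1)$. So the $G_{a,\tau}$ are independent up to an error $o(1)$ in total variation.

For fixed $n$, Theorem \ref{thmLPP} now gives the profile $1-F_\GUE(2^{-2/3}c)^n$ at time $(T+cT^{1/3})/\gamma$. Since $1-F_\GUE(x)\sim e^{-4x^{3/2}/3}/(16\pi x^{3/2})$, letting $n\to\infty$ slowly enough gives the Gumbel profile on a window $o(N^{1/3})$.

Finally let $n=\lfloor N^{0.01}\rfloor$ and $u_0=4J(\tau-1)$. Put $u_1=u_0+\delta N^{1/3}\log^{2/3}N$ with $\delta>0$ small. By \eqref{tail2}, $N^{-0.005}\le\Pb(G_{a,\tau}>u_1)\le N^{-\delta'}$ for some $\delta'>0$, while $\Pb(G_{a,\tau}>u_0)\ge1/C$. By log-concavity, all hazard rates beyond $u_1$ are at least $\eta/C$. So the sum $\sum_a\Pb(G_{a,\tau}>u)$ has uniformly small terms, diverges at $u_1$, and then decays exponentially at rate at least $\eta/C$. The window is therefore $O(1/\eta)$.
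\end{proof}

\section{Proof of the lower bound}\label{seclower}
We separate the outlying particles, and then the outlying holes, from the rest of the system.

\begin{tthm}\label{lower}
In the setting of Theorem \ref{main},
\[
\liminf_{N\to\infty}d_{\xi^N}(t_N)\ge1-\B(x_1,\dots,x_m)\,\B(x'_1,\dots,x'_m)\,F-C/\log m .
\]
\end{tthm}
\begin{proof}[Proof, assuming Proposition \ref{stable} and Theorem \ref{compare}]
Write $t=t_N$. By \eqref{stat}, $1-d_{\xi^N}(t)$ is at most $CQ^m$ plus the probability that at time $t$ all particles are $>-m$ and all holes are $\le m$.

Give second class to the set $A$ of the $\min(m,k)$ leftmost particles, and let $B$ be the rest. The $i$th particle is always at a site $\le i$. So Proposition \ref{split}(b) gives $A_t\subset(-\infty,2m]$ with probability at least $1-CQ^m$. By Proposition \ref{split}(a),
\[
1-d_{\xi^N}(t)\le P_t^A(\text{all particles}>-m)\;P_t^B(\text{all holes}\le2m)+CQ^m .
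\]
By Proposition \ref{BM} the first factor is at most $\B(x_1,\dots,x_m)+o(1)$. If $k<m$, the missing entries are $+\infty$.

Reflect the holes of $B$ by $x\mapsto2m+1-x$. They form an ASEP $\tilde Y$ on a segment, and the second factor is the probability that $\tilde Y_t\subset\Z_{>0}$. The $j$th hole of $B$ from the right starts in $\lambda'_j-j+1+[0;m]$. Hence
\[
\lambda_j'-2m\le j-\tilde y_j\le\lambda'_j-m .
\]
Split off the $\min(m,|\tilde Y|)$ leftmost particles of $\tilde Y$ by Proposition \ref{split}(a). They contribute at most $\B(x'_1,\dots,x'_m)+o(1)$. The diagram of the remaining particles contains $\lambda'-(3m,3m)$. By \eqref{Uup} and transposition, they contribute at most
\[
\Pb\big(\lambda^{>m^{10}}-(3m,3m)\subset\mu_t\big)\le\Pb\big(G(\lambda^{>m^{10}})\le\gamma t\big)+C/\log m .
\]
The inequality is Theorem \ref{compare} followed by Proposition \ref{stable}. It remains to note that $F_{m^{10}}\le F$.
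\end{proof}

\section{Comparison with last passage percolation}\label{seccomp}
\subsection{Non-intersecting lines}
Consider the directed graph on $\Z\times\Z_{\ge0}$ with \emph{flat} edges $(x-1,z)\to(x,z)$ and \emph{up} edges $(x-1,z)\to(x,z+1)$. We say that these edges belong to site $x$. The one-step path matrix is $E=1+S$, where $S(z,z')=\mathbf 1_{\{z'=z+1\}}$.

Choose uniformly a family of disjoint paths, or \emph{lines}, $z_1<\dots<z_n$ with $z_l(-a)=l-1$ and $z_l(a)=a+l-1$. This is a lozenge tiling of a hexagon. Note that $z_l(x)\ge x_++l-1$. We will let $a\to\infty$ with $a^2/n\to s>0$.

Let $P_{i,j}(u)$ be the coefficient of $\zeta^i$ in $(1-\zeta)^je^{u\zeta}$. Define row vectors $f_x$ and column vectors $h_x$, indexed by $z\ge0$, by
\[
f_{x,z}(u)=e^{-u/2}P_{z,z-x}(u),\qquad h_{x,z}(u)=e^{-u/2}P_{z-x,z}(u).
\]
We have $h_{x,z}=0$ for $z<x$. From $P_{i,j+1}=P_{i,j}-P_{i-1,j}$ and $P_{i,j}'=P_{i-1,j}$ we get
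\begin{equation}\label{rec}
f_{x+1}=f_xE,\quad h_{x-1}=Eh_x,\quad f_x'=f_{x-1}S-\tfrac12f_x,\quad h_x'=\tfrac12h_x-Sh_{x+1}.
\end{equation}
Let $\psi^\alpha_n$ be the orthonormal Laguerre functions for the weight $u^\alpha e^{-u}$, with positive leading coefficients. A vertex $V=(x,z)$ with $z\ge x_+$ corresponds to $(i,j)=(z,z-x)$ and has depth $|V|=z-x_+$. The explicit formula for Laguerre polynomials gives
\begin{equation}\label{lag}
f_{x,z}=\sqrt{j!/i!}\;u^{x/2}\psi^{|x|}_{|V|},\qquad h_{x,z}=\sqrt{i!/j!}\;u^{-x/2}\psi^{|x|}_{|V|}.
\end{equation}

\begin{prop}\label{fred}
Fix $b<0<b'$. Between these columns, put weights on vertices and edges, and possibly add weighted edges while keeping the graph planar. Let $\Pi$ be the resulting path matrix. Suppose that $M=E^{b'-b}-\Pi$ is banded with exponentially decaying entries. Then the weighted number of families, divided by the original number, converges to
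\[
\det(1-\K)_{L^2(s,\infty)},\qquad\K(u,u')=f_b(u)\,M\,h_{b'}(u').
\]
\end{prop}
\begin{proof}
Let $\mathsf F_x$ count paths from the $n$ sources to column $x$, and $\mathsf H_x$ paths from column $x$ to the $n$ sinks. They obey the first two relations in \eqref{rec}, and row $z$ of $\mathsf H_x$ vanishes for $z<x$. Solving these relations recursively in $z$ gives $\mathsf F_b=\mathsf F_0E^b$ and $\mathsf H_{b'}=\mathsf L\mathsf H_0$. Here $E^b$ is upper triangular, $\mathsf L$ is lower triangular, and both have polynomially bounded entries. Likewise $f_b=f_0E^b$ and $h_{b'}=\mathsf Lh_0$. By the Lindstr\"om--Gessel--Viennot lemma the ratio is
\[
\frac{\det(\mathsf F_b\Pi\mathsf H_{b'})}{\det(\mathsf F_0\mathsf H_0)}=\det(1-E^bM\mathsf L\,\mathsf P),\qquad\mathsf P=\mathsf H_0(\mathsf F_0\mathsf H_0)^{-1}\mathsf F_0 .
\]
The fixed matrix $E^bM\mathsf L$ decays exponentially and so is trace class. Since $f_{0,z}=h_{0,z}=\psi^0_z$, it suffices to show that $\mathsf P$ converges strongly to $\mathbf 1_{(s,\infty)}$, written in this basis. We use the method of \cite{BO}.

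Put $n'=n+a$. The rows of $\mathsf F_0=\mathsf H_0^{\top}$ are the coefficient vectors of $\zeta^l(1+\zeta)^a$, $0\le l<n$. So $\mathsf P$ is the orthogonal projection onto the vectors on $[0,n')$ that are orthogonal to $(-1)^zz^j$ for all $j<a$. The symmetric operator
\[
\varphi\mapsto(z+1)(n'-1-z)\big(\varphi(z)-\varphi(z+1)\big)+z(n'-z)\big(\varphi(z)-\varphi(z-1)\big)
\]
maps $z^j$ to $j(j+1)z^j$ plus lower terms. Conjugate it by $(-1)^z$ and divide by $n'$. Then $\mathsf P$ is its spectral projection for $[a(a+1)/n',\infty)$. Its entries converge to $2z+1$ on the diagonal and $z+1$ next to it. This is the essentially self-adjoint Jacobi matrix of multiplication by $u$ in the basis $\psi^0_z$. The limit has no eigenvalues, so the spectral projections converge strongly.
\end{proof}

Put $v_V=\psi^{|x|}_{|V|}\mathbf 1_{(s,\infty)}$. By Proposition \ref{fred} all local statistics converge. By \eqref{lag}, each column becomes determinantal with kernel $\langle v_V,v_{V'}\rangle$. This is the discrete Laguerre ensemble. It has infinitely many points, so the lines converge jointly in law to $z_1<z_2<\cdots$. We work with this limit. Combinatorial inequalities are proved for finite $a$ and pass to the limit. As $s\to0$, column $0$ fills up and the lines freeze to $z_l(x)=x_++l-1$.

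The edges of one site are determinantal too, with kernel $\int_s^\infty h_{\text{head}}f_{\text{tail}}$. By \eqref{lag} the integrand contains a factor $u^{-1/2}\le s^{-1/2}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{edge1}
\Pb(\text{a given up edge ending at height $i$ is used})\le\sqrt{i/s}.
\end{equation}
Next take two edges $V\to\bar V$ and $V'\to\bar V'$ leaving column $x$, with $V'$ above $V$. If both are up edges and $x\le0$, or both are flat and $x\ge0$, the same argument in the exterior square gives
\begin{equation}\label{edge2}
\Pb(\text{both are used})\le\frac{\min(|V'|,|\bar V'|)+1}{s}\,\|v_V\wedge v_{V'}\|\,\|v_{\bar V}\wedge v_{\bar V'}\| .
\end{equation}

We use two more known facts. The main theorem of \cite{BO}, with particle-hole symmetry, states that for $s=\gamma t$ and $\zeta>0$
\begin{equation}\label{BO}
\E\prod_{l\ge0}\big(1+\zeta Q^{n_{\omega_t}(x)+l}\big)^{-1}=\E\prod_{l\ge1}\big(1+\zeta Q^{z_l(x)}\big)^{-1}.
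\end{equation}
The second is Holley's inequality \cite{Ho}. Let $\Omega,\Omega'$ be finite sets of families such that $\min(z,z')\in\Omega$ and $\max(z,z')\in\Omega'$ for all $z\in\Omega$, $z'\in\Omega'$. Then the uniform law on $\Omega'$ stochastically dominates that on $\Omega$.

\subsection{The backward equation}
For finite $Y$ and $r\ge0$, line $l$ has the gap $g_l=r+z_l-n_Y$. Let $W^l$ be the weight \eqref{W} of this gap, and put
\[
\Phi_r(s,Y)=\E\prod_{l\ge1}W^l .
\]
Then $\Phi_0(0+,Y)=\mathbf 1_{\{Y\subset\Z_{>0}\}}$. By Proposition \ref{fred}, $\Phi_r=\det(1-\K_Y)$. The matrix $\Pi$ is the ordered product, over the sites of $(b,b']\supset Y$, of $E$ for a hole and
\[
D_i=S+\mathrm{diag}\big(1-Q^{r+z-i+1}\big)_{z\ge0}
\]
for the $i$th particle.

Suppose that exactly one of the sites $x,x+1$ is occupied, by particle $i$. Let $Y^0$ and $Y^1$ have this particle at $x$ and at $x+1$, and put
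\[
\phi_x(\theta)=\det\big(1-(1-\theta)\K_{Y^0}-\theta\K_{Y^1}\big)_{L^2(s,\infty)} .
\]
The only nonzero entries of $ED_i-D_iE$ are $(1-Q)Q^g$ at $(z,z+1)$, where $g=r+z-i+1$ is the gap in column $x-1$. So $\phi_x(\theta)$ is obtained from the weighted graph of $Y^0$ by adding \emph{extra edges} $(x-1,z)\to(x+1,z+1)$ of weight $\theta(1-Q)Q^g$. These run through faces, and a path that reaches a negative gap has weight $0$. Hence $\phi_x$ is a power series with nonnegative coefficients.

\begin{prop}\label{backward}
Let $\Gen$ be the generator of ASEP, acting on $Y$. Then
\begin{equation}\label{sub}
0\le\Gen\Phi_r-\gamma\partial_s\Phi_r\le\sum_x\phi_x''(1).
\end{equation}
Moreover, for every $\Lambda$,
\begin{equation}\label{ident}
\Pb\big(z_1(i-j)\ge i\text{ for all }(i,j)\in\Lambda\big)=\Pb(G(\Lambda)\le s).
\end{equation}
\end{prop}
\begin{proof}
For consecutive factors $X,X'$, the part of $\Gen$ at this pair of sites sends $XX'$ to $\gamma(SX'-XS)$. Indeed, for $EE$ and $D_iD_{i+1}$ both sides vanish. For $D_iE$ both have only the entries $\gamma Q^g$ at $(z,z+1)$, and for $ED_i$ both have $-\gamma Q^{g+1}$. The sum over pairs telescopes:
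\[
\Gen(E\Pi E)=\gamma(S\Pi E-E\Pi S)=\gamma(S\Pi-\Pi S).
\]
By \eqref{rec}, $(\partial_u+\partial_{u'})\K_Y=f_{b-1}(\Pi S-S\Pi)h_{b'+1}$. Therefore
\[
\Gen\K_Y=\gamma(\partial_u+\partial_{u'})\K_Y .
\]
The kernel $\K_Y(s+\cdot,s+\cdot)$ is $C^1$ in trace norm, because $M$ decays exponentially while the norms of $f,h$ and their derivatives grow polynomially in $z$. The differential of the determinant is linear. So $\gamma\partial_s\Phi_r$ is the sum of $p\phi_x'(0)$ over right jumps and $-q\phi_x'(1)$ over left jumps. The middle expression in \eqref{sub} is thus a sum of terms
\[
p\big(\phi_x(1)-\phi_x(0)-\phi_x'(0)\big)\qquad\text{and}\qquad q\big(\phi_x(0)-\phi_x(1)+\phi_x'(1)\big),
\]
each of which lies in $[0,\phi''_x(1)]$.

The entries of $\Pi$ are polynomials in $Q$, so the same holds at $Q=0$. Then only one extra edge has nonzero weight, and $\phi_x$ is affine. So $\Phi_0(s,Y)=\Pb(z_1\ge n_Y)$ is a bounded solution of the backward equation of TASEP. It therefore equals the probability that TASEP empties $\lambda(Y)$ by time $s$. The removal times of the cells obey the last passage recursion, run towards $(1,1)$. So this probability is $\Pb(G(\lambda(Y))\le s)$, which gives \eqref{ident}.
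\end{proof}

\subsection{Regularity of the lowest line}
\begin{prop}\label{reg}
Let $V=(x,z)$ have depth $m\ge0$, and suppose $\Pb(z_1(x)\ge z)\ge1/(m+2)$. Then
\begin{align}
\Pb(z_1(x)=z)&\le C(m+1)^{-1/4}\,\Pb(z_1(x)\le z)+C(m+1)^{-3},\label{reg1}\\
\|v_{(x,z-d)}\wedge v_V\|^2&\le C\,\frac{d^4\log^4(m+2)}{m+1}\,\|v_V\|^2\qquad(1\le d\le m).\label{reg2}
\end{align}
\end{prop}
\begin{proof}
We may assume that $m$ is large. Index the column by depth, and put $\alpha=|x|$, $\ce=(m,m+\alpha)$, $w=w(\ce)$ and $\Theta=\sum_{j\le m}\|v_j\|^2$. A set is empty with probability at most $\exp(-\text{trace of the kernel on it})$. Hence
\[
\Theta\le1+\log(m+2),\qquad\Pb(z_1(x)\le z)\ge\Theta/(1+\Theta).
\]
By \eqref{ident} and \eqref{tail}, $s\ge T(\ce)-Cw\log m$.

Let $n=\lfloor m^{1/3}/\log m\rfloor$ and $m-n<j<m$. With $a_j=\sqrt{j(j+\alpha)}$ we have $w=a_mm^{-2/3}$, and the three-term recurrence is $u\psi_j=a_{j+1}\psi_{j+1}+(2j+\alpha+1)\psi_j+a_j\psi_{j-1}$. It gives
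\[
a_m|\psi_{j+1}-2\psi_j+\psi_{j-1}|\le|u-T(\ce)||\psi_j|+Cw\big(|\psi_{j-1}|+|\psi_j|+|\psi_{j+1}|\big).
\]
Let $s'=T(\ce)+C_0w\log m$. The integral $\int_{s'}^\infty\psi_j^2$ is the probability that depth $j$ is occupied at parameter $s'$. So it is at most $\Pb(G(\ce)>s')\le m^{-20}$ if $C_0$ is large. The recurrence also gives $\|(u-T(\ce))^2\psi_j\|\le Ca_m^2$. By Cauchy--Schwarz, $\int_{s'}^\infty(u-T(\ce))^2\psi_j^2\le Ca_m^2m^{-10}$. With $\mathcal M=\max_{m-n\le j\le m}\|v_j\|$ we conclude that
\[
\|v_{j+1}-2v_j+v_{j-1}\|\le C\mathcal M\,m^{-2/3}\log m+Cm^{-5}.
\]
So on $[m-n,m]$ the sequence $v_j$ is within $C\mathcal M/\log m+Cm^{-4}$ of an affine sequence. For an affine sequence, the largest squared norm is at most a constant times the average. It follows that
\[
\mathcal M^2\le C\Theta/n+Cm^{-8},\qquad\|v_{j+1}-v_j\|\le C\mathcal M/n+Cm^{-4}\quad(m-n\le j<m).
\]
The first bound gives \eqref{reg1}, since $\Pb(z_1(x)=z)\le\|v_m\|^2$. The second gives \eqref{reg2} for $d\le n$, since $\|v_{m-d}\wedge v_m\|\le\|v_m-v_{m-d}\|\|v_m\|$. For $d>n$ we have $d^4\ge m$, and \eqref{reg2} is trivial.
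\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}]
We first show that for $\Lambda$ of depth at least $m$,
\begin{equation}\label{anti}
\Pb\Big(\min_{(i,j)\in\Lambda}\big(z_1(i-j)-i\big)=0\Big)\le Cm^{-1/4}.
\end{equation}
Keep only the maximal cells. We may assume that each satisfies the hypothesis of Proposition \ref{reg}, as otherwise \eqref{anti} is immediate. For $\ce=(i,j)$ and $x=i-j$, let $\mathcal A_\ce$ be the event that $\ce$ is the minimizer with the smallest $x$.

Apply Holley's inequality to the families with $z_1(x)=z+1$, lowered by one, and to the families with $z_1(x)=z$. It shows that $\Pb(\mathcal A_\ce\mid z_1(x)=z)$ is nonincreasing in $z$. With \eqref{reg1} this gives
\[
\Pb(\mathcal A_\ce,\,z_1(x)=i)\le Cm^{-1/4}\,\Pb(\mathcal A_\ce)+C|\ce|^{-3}.
\]
Summing over $\ce$ proves \eqref{anti}.

By \eqref{ident}, the left side of \eqref{anti} equals $\Pb(G(\Lambda)\le s<G(\Lambda+(1,1)))$. Let $\Lambda_n$ consist of the cells with depth in $[2^nm,2^{n+1}m)$, and let $r_n=\lfloor(2^{n+1}m)^{1/5}\rfloor$. Both before and after the move, the passage time of this group lies between the two values $G(\Lambda_n\mp(r_n,r_n))$. The total error is at most $C\sum_nr_n(2^nm)^{-1/4}\le Cm^{-1/20}$.
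\end{proof}

\subsection{The error term}
We now bound the right side of \eqref{sub}. Throughout this subsection,
\[
m\le k\le\exp(m^{1/1000}),\qquad\ell=\ell(k),\qquad R=\lfloor m^{1/5}/4\rfloor,\qquad\epsilon=R^{-1/8},\qquad r=2R .
\]
Call $Y$ \emph{$s$-good} if $\Pb(z_1(x)\ge n_Y(x)-R)\ge\epsilon$ for all $x$.

\begin{prop}\label{defect}
If $|Y|\le k$ and $Y$ is $s$-good, then $\sum_x\phi''_x(1)\le C\ell^{13}\epsilon/s$.
\end{prop}
\begin{proof}
\emph{Step 1: consequences of goodness.} Let $V=(x,z)$ with $x_+\le z\le n_Y(x)-3R/2$. Then $\Pb(z_1(x)\ge z)\ge\epsilon$. Fischer's determinant inequality gives
\begin{equation}\label{pin}
\Pb(z_1(x)=z)\ge\Pb(z_1(x)\ge z)\,\|v_V\|^2\ge\epsilon\|v_V\|^2 .
\end{equation}
Suppose also that $|V|\le R$. Let $\ce$ and $\ce'$ be the cells of $(x,z+1)$ and $(x,z+\lfloor R/2\rfloor)$. Goodness and \eqref{tail} give $s\ge T(\ce')-Cw(\ce')\log R$. Both $w(\ce)$ and $w(\ce')$ are at most $C\sqrt{R+|x|}$, while $T(\ce')-T(\ce)\ge\sqrt{R(R+|x|)}/C$. Hence
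\[
\Pb(z_1(x)\le z)=\Pb(G(\ce)>s)\le Ce^{-\sqrt R/C}\le k^{-2}.
\]
In particular Proposition \ref{reg} applies at $V$, whatever its depth. Let $g_*$ be the minimum of $g_1$ over the corners of $Y$. For each value of $g_*$ in $[-\ell-1,\ell+1]$, use the last bound at depths up to $R$ and \eqref{anti} at larger depths. This yields
\begin{equation}\label{gmin}
\Pb(|g_*|\le\ell+1)\le C\ell R^{-1/4}.
\end{equation}

\emph{Step 2: removing the extra edges.} Fix $x$ and $i$ as in the definition of $\phi_x$. Let $\hat W$ be the product of the positive parts of the factors of $W^1$, omitting particle $i$. Let $\mathcal E_{d,d'}$ be the event that there are lines with gaps $d$ and $d'$ in column $x-1$, and that both go flat at site $x$ and up at site $x+1$. We claim that
\begin{equation}\label{phi2}
\phi_x''(1)\le2\sum_{0\le d<d'}(d'+1)^2Q^{d+d'}\,\E\big[\hat W;\mathcal E_{d,d'}\big].
\end{equation}
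Indeed, $\phi''_x(1)/2$ counts families in which two marked lines $l<l'$ use extra edges, with gaps $d<d'$. All gaps are nonnegative, so $l'\le d'+1$. Fix all lines outside column $x$. At $\theta=1$, the total weight with which the unmarked lines cross sites $x$ and $x+1$ is a minor of $ED_i$. This minor is at most the number of their disjoint crossings in the original graph.

Into such a crossing insert line $l$, going flat and then up. If its middle vertex is taken, it is taken by line $l-1$ going up and then flat. Change that line to go flat and then up, and continue downwards as long as necessary. Do the same for $l'$. The result and the two numbers of changed lines determine the crossing, so this map is at most $l'^2$-to-one. The weights at all other sites multiply to at most $\hat W$. This proves \eqref{phi2}.

\emph{Step 3: replacing $\hat W$ by an increasing event.} Put $\Sigma=\sum_{y\text{ corner}}Q^{g_1(y)}$, and suppose $\hat W\ge k^{-10}$. Then $g_1\ge-1$, and the sum of $Q^{g_1}$ over the sites where $g_1$ decreases is at most $C\ell$. Each level is crossed upwards at most once more than downwards. So the same bound holds for the sum over all sites where $g_1$ changes.

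Let $\mathcal N$ be the event that there are $\ell$ consecutive corners $y$ for which line $1$ goes up at site $y$ and flat at site $y+1$. Off $\mathcal N$, charge each corner except the last $\ell+1$ to the next site where $g_1$ changes. The gap there differs by one, and no site is charged more than $\ell+2$ times. Hence the increasing event $\mathcal A=\{\Sigma\le C_1\ell^2\}$ occurs, for a suitable constant $C_1$.

If line $1$ goes up and then flat, its middle vertex can always be lowered. Corners are not adjacent, so these changes can be made independently. Away from columns $x-1,x,x+1$ they preserve $\mathcal E_{d,d'}$. Hence $\Pb(\mathcal N\mid\mathcal E_{d,d'})\le k2^{2-\ell}$, and
\[
\E[\hat W;\mathcal E_{d,d'}]\le\Pb(\mathcal A\cap\mathcal E_{d,d'})+2k^{-10}\,\Pb(\mathcal E_{d,d'}).
\]
Apply \eqref{edge2} to the two up edges of $\mathcal E_{d,d'}$ if $x\le0$, and to its two flat edges if $x\ge1$. It gives $\Pb(\mathcal E_{d,d'})\le(k+d'+1)/s$. There are at most $2k$ values of $x$. So the terms with $k^{-10}$, and all terms with $d'>\ell$, contribute at most $C/(ks)$ in total.

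\emph{Step 4: replacing two lines by one.} Let $d'\le\ell$, and let $V',\bar V'$ be the ends of the upper of the two edges just chosen. By \eqref{edge2}, \eqref{reg2} and \eqref{pin},
\[
\Pb(\mathcal E_{d,d'})\le\frac{C\ell^8}{s}\|v_{V'}\|\|v_{\bar V'}\|\le\frac{C\ell^8}{\epsilon s}\sum_{V\in\{V',\bar V'\}}\Pb(\text{line $1$ visits }V).
\]
Partition $\mathcal E_{d,d'}$ according to the index $l'\ge2$ of the upper line and the positions of lines $1,\dots,l'$ in columns $x-1,x,x+1$. If line $l'$ has heights $(z,z,z+1)$ there, then line $l\le l'$ has heights at most $(z,z,z+1)+l-2$. In a family whose line $1$ visits $V$, line $l$ has heights at least $(z-1,z,z)+l-1$, which is no smaller. So Holley's inequality gives
\[
\Pb(\mathcal A\mid\mathcal E_{d,d'})\le\Pb(\mathcal A\mid\text{line $1$ visits }V).
\]
Therefore $\Pb(\mathcal A\cap\mathcal E_{d,d'})\le C\ell^8(\epsilon s)^{-1}\,\Pb(\mathcal A,\ |g_1(x)-d'|\le1)$.

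Insert this into \eqref{phi2} and sum over $x$. If $x$ is not a corner, then $x+1\in Y$ and the next corner $y$ has $g_1(y)\le g_1(x)$. On $\mathcal A$ we have $g_*\ge-\ell$. Thus
\[
\sum_x\phi_x''(1)\le\frac{C\ell^{10}}{\epsilon s}\,\E\big[\Sigma;\ \mathcal A,\ |g_*|\le\ell+1\big]+\frac{C}{ks}.
\]
The claim follows from the definition of $\mathcal A$ and \eqref{gmin}.
\end{proof}

\begin{prop}\label{rows}
If $\Lambda$ has depth at least $m$ and lies in the first $k$ rows, then for all $t>0$,
\[
\Pb(\Lambda\subset\mu_t)\le\Pb(G(\Lambda)\le\gamma t)+Cm^{-1/100}.
\]
\end{prop}
\begin{proof}
For any $\Gamma$ in the first $k$ rows and any integer $b\ge0$,
\begin{equation}\label{horiz}
\Pb\big(G(\Gamma-(0,b))\le s\big)\le\Pb(G(\Gamma)\le s)+bk^{3/2}s^{-1/2}.
\end{equation}
Indeed, in terms of \eqref{ident}, the two events differ only if line $1$ uses one of at most $bk$ given up edges ending at heights $\le k$. Now apply \eqref{edge1}.

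Put $s_0=\gamma t$ and $s_1=s_0k^{-14}$. Let $b=\lfloor k^3\sqrt{s_1}\rfloor$ if $s_1\ge k^{-2}$, and $b=0$ otherwise. We claim that for $|Y|\le k$,
\begin{equation}\label{term}
U_{s_1/\gamma}(Y)\le\Phi_{2R}(s_1,Y+b)+C/k .
\end{equation}
By \eqref{Wlow}, applied to all lines, $\Phi_{2R}(s_1,Y+b)\ge\Pb(G(\lambda(Y+b))\le s_1)-CkQ^{2R}$. If $b=0$, then with probability at least $1-C/k$ no particle moves, and \eqref{term} follows. So let $b\ge k^2$.

The leftmost particle is dominated by a free random walk. If $y_1\le-s_1-b/2$, Chebyshev's inequality gives $U_{s_1/\gamma}(Y)\le C/k$. Otherwise $\lambda(Y+b)$ is empty or lies in a $k\times j$ rectangle with $j+k\le s_1-b/4$. Now $G(k,j)-j-k$ is at most twice the sum, over rows, of the largest absolute centred partial sum of the weights. By Doob's inequality this bound has mean at most $4k\sqrt j$. Hence $\Pb(G(k,j)>s_1)\le C/k$, which proves \eqref{term}.

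Run ASEP from $Y=Y_{\Lambda^-}$, and write $s=s_0-\gamma\tau$ at time $\tau$. Stop as soon as $s=s_1$ or $Y_\tau$ is not $s$-good. In the second case, $\Pb(z_1(x)\ge n_{Y_\tau}(x)-R)\le\epsilon$ for some $x$. Then \eqref{Uup}, and \eqref{BO} with $\zeta=Q^{R/2-n_{Y_\tau}(x)}$, give $U_{s/\gamma}(Y_\tau)\le2\epsilon$. Before we stop, $Y_\tau+b$ is $s$-good as well. By the strong Markov property, \eqref{term}, Dynkin's formula, \eqref{sub} and Proposition \ref{defect},
\[
U_t(Y)\le\Phi_{2R}(s_0,Y+b)+C\ell^{13}\epsilon\log(s_0/s_1)+2\epsilon+C/k .
\]
The error terms are at most $C\ell^{14}\epsilon\le Cm^{-1/100}$. The weight vanishes when $g_1$ becomes negative, so \eqref{ident} and \eqref{horiz} give
\[
\Phi_{2R}(s_0,Y+b)\le\Pb\big(G(\Lambda^--(2R,2R))\le s_0\big)+C/k .
\]
We conclude with \eqref{Ulow} and Proposition \ref{stable}.
\end{proof}

\subsection{Proof of Theorem \ref{compare}}
Put $s=\gamma t$. By \eqref{Uup}, the left inequality in \eqref{sub}, and \eqref{Wlow},
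\[
\Pb(\Lambda\subset\mu_t)\ge U_t(Y_\Lambda)\ge\Phi_0(s,Y_\Lambda)\ge\Pb(G(\Lambda^+)\le s)-C/m .
\]
With Proposition \ref{stable} this gives one direction.

For the other, fix $n$. Let $\delta(m)$ be the supremum of $\Pb(\Lambda\subset\mu_t)-\Pb(G(\Lambda)\le s)$ over $\Lambda\subset[m;n]^2$. Then $\delta(m)=0$ for $m>n$. By iteration it suffices to prove, with $C$ independent of $n$ and $t$, that
\begin{equation}\label{recur}
\delta(m)\le\delta(m^2)+C/\log m .
\end{equation}

Let $H=\lfloor10^{-4}\log m\rfloor$. For $K=m^{20^h}$, $0\le h<H$, consider deleting from $\Lambda$ all cells with a coordinate in $(K,K^{20}]$. A given cell is deleted for at most two values of $h$. So for some $h$ the deletion raises $\Pb(G(\Lambda)\le s)$ by at most $2/H$. It cannot lower $\Pb(\Lambda\subset\mu_t)$. We may thus assume that $\Lambda=\Lambda_1\cup\Lambda_2\cup\Lambda_3$, where
\[
\Lambda_1\subset\{i\le K\},\qquad\Lambda_2\subset\{i>K^{20},\ j\le K\},\qquad\Lambda_3\subset\{i,j>K^{20}\}.
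\]

Split $Y_{\Lambda^-}$ into its $K$ leftmost particles $A$ and the rest $B$. (If $B$ is empty, no splitting is needed.) Proposition \ref{split} with $M=\ell(m)$ gives
\[
U_t(Y_{\Lambda^-})\le U_t(A)\,U_t(B-K+M)+C/m .
\]
The diagram of $A$ contains $\Lambda_1^-$. The diagram of $B-K+M$ contains $(\Lambda_2\cup\Lambda_3)^--(K,M)$. Apply \eqref{Ulow} and \eqref{Uup}, transpose the latter set, and repeat. We obtain
\[
\Pb(\Lambda\subset\mu_t)\le\prod_{a=1}^3\Pb(\tilde\Gamma_a\subset\mu_t)+C/m .
\]
Here $\tilde\Gamma_a$ arises by moving each cell $\ce$ by $O(\log|\ce|)$ in
\[
\Gamma_1=\Lambda_1,\qquad\Gamma_2=\Lambda_2-(K,0),\qquad\Gamma_3=\Lambda_3-(K,K).
\]
Since $\log K\le(m/2)^{1/1000}$, Proposition \ref{rows} applies to $\tilde\Gamma_1$ and to the transpose of $\tilde\Gamma_2$. Also $\tilde\Gamma_3\subset[m^2;n]^2$. With Proposition \ref{stable},
\[
\Pb(\Lambda\subset\mu_t)\le\prod_{a=1}^3\Pb(G(\Gamma_a)\le s)+\delta(m^2)+Cm^{-1/100}.
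\]

Let $G_1,G_2,G_3$ be the passage times to $\Lambda_1,\Lambda_2,\Lambda_3$ from $(1,1)$, $(K+1,1)$ and $(K+1,K+1)$ respectively. They use disjoint weights, $G_a$ has the law of $G(\Gamma_a)$, and $G_a\le G(\Lambda_a)$. So the last product exceeds $\Pb(G(\Lambda)\le s)$ by at most
\[
\sum_{a=2,3}\big(\Pb(G(\Gamma_a)\le s)-\Pb(G(\Lambda_a)\le s)\big).
\]
The term $a=3$ is at most $C/K$ by Proposition \ref{stable}. If $s\ge K^{10}$, so is the term $a=2$, by the transpose of \eqref{horiz}. If $s<K^{10}$ and $\Lambda_2\neq\emptyset$, then $G_2$ is at least a sum of $K^{20}/2$ weights, so $\Pb(G_2\le s)\le C/K$. This proves \eqref{recur}.\qed

\section{Upper bound}\label{secupper}
\begin{tthm}\label{upper}
There are $\varepsilon_m\to0$, depending only on $p$, such that in the setting of Theorem \ref{main},
\[
\limsup_{N\to\infty}d_{\xi^N}(t_N)\le1-\B(x_1,\dots,x_m)\,\B(x'_1,\dots,x'_m)\,F_m+\varepsilon_m .
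\]
\end{tthm}

\subsection{Hitting time}
Write $t=t_N$ and $\hat\lambda=\lambda\cup[1;m]^2$. Let $\mathfrak H$ be the time at which the free chain started from $\hat\lambda$ hits $\emptyset$. This chain contains the chain started from $\xi^N$. By \eqref{stat}, with probability at least $1-CQ^m$ it also contains a stationary chain. In that case these two have coalesced by time $\mathfrak H$. So
\begin{equation}\label{hit}
1-d_{\xi^N}(t)\ge\Pb(\mathfrak H\le t)-CQ^m .
\end{equation}
Let $P_\tau(\cdot,\cdot)$ be the transition probabilities of the free chain, and let $J=\lfloor m^{1/5}\rfloor$. By the strong Markov property,
\begin{equation}\label{occ}
\frac1J\int_{t-J}^tP_\tau(\hat\lambda,\emptyset)\,d\tau\le\Pb(\mathfrak H\le t)\cdot\frac1J\int_0^JP_\tau(\emptyset,\emptyset)\,d\tau .
\end{equation}
The last factor tends to $\pi_0$ as $m\to\infty$.

\subsection{Proof of Theorem \ref{upper}}
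By \eqref{hit} and \eqref{occ} it suffices to show that, uniformly in $\tau\in[t-J,t]$,
\begin{equation}\label{goal}
P_\tau(\hat\lambda,\emptyset)/\pi_0\ge\B(x_1,\dots,x_m)\,\B(x'_1,\dots,x'_m)\,F_m-C/\log m-o(1).
\end{equation}
Let $Y$ be the state of the free chain with diagram $\hat\lambda$. By Proposition \ref{dual}, $P_\tau(\hat\lambda,\emptyset)=\E W_0(Y,\omega_\tau)$. Here the gap $g(x)$ is the number of cells of $\mu_\tau$ on the diagonal $i-j=x$, minus the same number for $\hat\lambda$. Let $D=n_Y(0)\ge m$. We claim that
\begin{equation}\label{frob}
W_0(Y,\omega_\tau)\ge\pi_0\prod_{i=1}^D\big(1-Q^{g(i-\hat\lambda_i)+1}\big)_+\big(1-Q^{g(\hat\lambda'_i-i)+1}\big)_+ .
\end{equation}
If $\hat\lambda\not\subset\mu_\tau$, both sides vanish. Otherwise, the down-steps of $g$ at sites $\le0$ occur among the sites $i-\hat\lambda_i$, $i\le D$. On $\Z_{>0}$ the gap goes from $g(0)$ to $0$. There its steps $n\to n-1$ can be paired with its steps $n-1\to n$, except for one step for each $1\le n\le g(0)$. The unpaired steps contribute at least $\pi_0$. The up-steps occur among the holes $\hat\lambda'_i-i+1$, $i\le D$. This proves \eqref{frob}.

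On the event $\{(\lambda^{>m})^+\subset\mu_\tau\}$, the factors with $i>m$ multiply to at least $1-C/m$. Put $A=\{y_1,\dots,y_m\}$ and
\[
\Psi(A)=\prod_{i\le m}\big(1-Q^{n_{\omega_\tau}(y_i)-i+1}\big)_+ .
\]
This is the product of the first factors with $i\le m$ in \eqref{frob}. Let $\Psi'$ be the product of the second ones. Both are increasing functions of $\mu_\tau$. The chain $\mu_\tau$ is monotone, starts from a fixed state, and jumps only between comparable states. So its law has positive correlations, by \cite{Ha} and approximation by boxes. Hence
\[
P_\tau(\hat\lambda,\emptyset)/\pi_0\ge\E\Psi(A)\cdot\E\Psi'\cdot\Pb\big((\lambda^{>m})^+\subset\mu_\tau\big)-C/m .
\]

Consider the first factor. For $b\ge0$ we have $\Psi(A)\ge\Psi(A-b)$, and
\[
W_0(A-b,\omega_\tau)-\Psi(A-b)\le\sum_{i\le m}\mathbf 1_{\{y_i-b\in\omega_\tau,\ n_{\omega_\tau}(y_i-b)\ge i\}}\,Q^{n_{\omega_\tau}(y_i-b)-i}.
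\]
For fixed $i$, different values of $b$ give different exponents. So the right side sums over $b$ to at most $Cm$. Average over $0\le b<t^{1/4}$ and use \eqref{Uup} and Proposition \ref{BM}. This gives $\E\Psi(A)\ge\B(x_1,\dots,x_m)-o(1)$. By transposition, $\E\Psi'\ge\B(x'_1,\dots,x'_m)-o(1)$.

By Theorem \ref{compare} and Proposition \ref{stable}, the third factor is at least
\[
\Pb\big(G(\lambda^{>m})\le\gamma t-J\big)-C/\log m .
\]
If $\lambda^{>m}$ is empty, this probability is $1$. Otherwise $G(\lambda^{>m}+(J,J))$ is at least a sum of $2J$ weights plus a copy of $G(\lambda^{>m})$. So the probability is at least
\[
\Pb\big(G(\lambda^{>m}+(J,J))\le\gamma t\big)-C/J\ge F_m-Cm^{-1/20}-o(1),
\]
again by Proposition \ref{stable}. This proves \eqref{goal}.\qed

\begin{thebibliography}{99}\small
\bibitem{ACH} A. Aggarwal, I. Corwin, M. Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. arXiv:2412.18117.
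\bibitem{An} E. Andjel. A correlation inequality for the symmetric exclusion process. \emph{Ann. Probab.} 16, 1988.
\bibitem{Ba} Yu. Baryshnikov. GUEs and queues. \emph{Probab. Theory Relat. Fields} 119, 2001.
\bibitem{BBHM} I. Benjamini, N. Berger, C. Hoffman, E. Mossel. Mixing times of the biased card shuffling and the asymmetric exclusion process. \emph{Trans. Amer. Math. Soc.} 357, 2005.
\bibitem{BCGR} E. Bisi, F. D. Cunden, S. Gibbons, D. Romik. The oriented swap process and last passage percolation. \emph{Random Struct. Algorithms} 60, 2022.
\bibitem{BO} A. Borodin, G. Olshanski. The ASEP and determinantal point processes. \emph{Comm. Math. Phys.} 353, 2017.
\bibitem{BN} A. Bufetov, P. Nejjar. Cutoff profile of ASEP on a segment. \emph{Probab. Theory Relat. Fields} 183, 2022.
\bibitem{CCK} V. Chernozhukov, D. Chetverikov, K. Kato. Comparison and anti-concentration bounds for maxima of Gaussian random vectors. \emph{Probab. Theory Relat. Fields} 162, 2015.
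\bibitem{CD} I. Corwin, E. Dimitrov. Transversal fluctuations of the ASEP, stochastic six vertex model, and Hall--Littlewood Gibbsian line ensembles. \emph{Comm. Math. Phys.} 363, 2018.
\bibitem{DEHP} B. Derrida, M. Evans, V. Hakim, V. Pasquier. Exact solution of a 1D asymmetric exclusion model using a matrix formulation. \emph{J. Phys. A} 26, 1993.
\bibitem{DI} P. Dupuis, H. Ishii. On Lipschitz continuity of the solution mapping to the Skorokhod problem, with applications. \emph{Stochastics} 35, 1991.
\bibitem{EK} N. El Karoui. On the largest eigenvalue of Wishart matrices with identity covariance when $n$, $p$ and $p/n$ tend to infinity. arXiv:math/0309355.
\bibitem{FN} P. L. Ferrari, P. Nejjar. Anomalous shock fluctuations in TASEP and last passage percolation models. \emph{Probab. Theory Relat. Fields} 161, 2015.
\bibitem{Ha} T. E. Harris. A correlation inequality for Markov processes in partially ordered state spaces. \emph{Ann. Probab.} 5, 1977.
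\bibitem{HR} J. M. Harrison, M. Reiman. Reflected Brownian motion on an orthant. \emph{Ann. Probab.} 9, 1981.
\bibitem{HS} J. He, D. Schmid. Limit profile for the ASEP with one open boundary. arXiv:2307.14941.
\bibitem{HN} D. A. Henriquez Bernal, P. Nejjar. Limit profiles of ASEP. arXiv:2512.14584.
\bibitem{Ho} R. Holley. Remarks on the FKG inequalities. \emph{Comm. Math. Phys.} 36, 1974.
\bibitem{Jo} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209, 2000.
\bibitem{KPS} I. Karatzas, S. Pal, M. Shkolnikov. Systems of Brownian particles with asymmetric collisions. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 52, 2016.
\bibitem{LL} C. Labb\'e, H. Lacoin. Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling. \emph{Ann. Probab.} 47, 2019.
\bibitem{LR} M. Ledoux, B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15, 2010.
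\bibitem{Ne} P. Nejjar. GUE$\times$GUE limit law at hard shocks in ASEP. \emph{Ann. Appl. Probab.} 31, 2021.
\bibitem{NQR} M. Nica, J. Quastel, D. Remenik. Solution of the Kolmogorov equation for TASEP. \emph{Ann. Probab.} 48, 2020.
\bibitem{Pak} I. Pak. Hook length formula and geometric combinatorics. \emph{S\'em. Lothar. Combin.} 46, 2001.
\bibitem{QS} J. Quastel, S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36, 2023.
\bibitem{Sch} G. M. Sch\"utz. Duality relations for asymmetric exclusion processes. \emph{J. Stat. Phys.} 86, 1997.
\bibitem{TW} C. A. Tracy, H. Widom. Asymptotics in ASEP with step initial condition. \emph{Comm. Math. Phys.} 290, 2009.
\bibitem{Z} L. Zhang. Cutoff profile of the Metropolis biased card shuffling. \emph{Ann. Probab.} 52, 2024.
\end{thebibliography}
\end{document}
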